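# Iwasawa main conjectures for Hida families over imaginary quadratic fields at inert primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be an imaginary quadratic field in which $p$ is inert, $\mathbf f$ a Hida family with large Galois image, and $\chi$ a finite order character of $K$. We prove the Euler system divisibility in the three-variable Iwasawa main conjecture for $\mathbf f_{/K}\otimes\chi$. The divisibility is integral, needs no hypothesis on denominators of Beilinson–Flach elements, and holds for every $\chi$, including the trivial character. For $\chi=\mathbb 1$ and families through elliptic curves we deduce the full main conjecture. The main step is to interpolate the cohomology classes of the non-ordinary theta series of $K$ by an integral power series on a Lubin–Tate group.

## 1. Introduction

Throughout, $K$ is an imaginary quadratic field of discriminant $D_K$ and $p\ge5$ is a prime inert in $K$. We write $F=K_p$, and $\Gamma_K=\mathrm{Gal}(K_\infty/K)$ for the Galois group of the $\mathbb Z_p^2$-extension.

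Büyükboduk and Lei formulated a three-variable main conjecture for a Hida family $\mathbf f$ over $K_\infty$, twisted by a character $\chi$ [BL, Conjecture 1.4.2]. Their Theorem 5.3.11 gives one divisibility after inverting $p$. It assumes that $\chi$ and $\chi^c$ differ on $G_F$. It also assumes an unproved hypothesis $(\mathbf{Bdd}_{s(\psi)})$, which bounds the denominators of signed Beilinson–Flach elements. We remove both assumptions and prove the divisibility integrally. For $\chi=\mathbb 1$ this leads to an equality.

### 1.1. Previous works

**Split primes.** When $p$ splits in $K$, the main conjecture over $K_\infty$ is known in many cases, by Skinner–Urban [SU] and Burungale–Castella–Skinner [BCS] among others. Euler systems over $K$ were obtained from Beilinson–Flach elements by Lei–Loeffler–Zerbes [LLZ]. Burungale and Sangiovanni Vincentelli [BSV] have recently constructed them by cupping integral theta classes with Eisenstein classes. The $p$-adic variation in these works relies on the ordinarity of the theta series.

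**Inert primes.** Here most results concern one line in $K_\infty$. Examples are the anticyclotomic results of Bertolini–Darmon [BD] and the cyclotomic results that follow from [Ka2]. The theta series are non-ordinary with unbounded slopes, so the Coleman family methods of [LZ] do not interpolate them. Beilinson–Flach classes over general non-ordinary deformation spaces remain conjectural [Gu, Conjecture 2.15]. To our knowledge, [BL] is the only earlier work that proves a divisibility over all of $K_\infty$.

The method of [BL] is to prove a divisibility on infinitely many cyclotomic lines and then patch. The criterion in Appendix A of that paper needs a further hypothesis. Indeed, in $\mathbb Z_p[[x_0,x_1]]$ the element $x_0-px_1$ divides $x_0$ modulo $x_0-p-p^{i+1}$ for every $i\ge1$, but it does not divide $x_0$. We therefore construct an Euler system over the whole family, and use neither that criterion nor the signed elements.

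### 1.2. The setting

Let $\chi$ be a finite order character of $G_K$, and $\mathfrak f$ the prime-to-$p$ part of its conductor. Let $\mathbf f$ be a branch of a primitive Hida family of tame level $N_f$, and $\Lambda_{\mathbf f}$ the normalisation of its coefficient ring. We take $\Lambda_{\mathbf f}$ to be an algebra over the integers $\mathcal O$ of a sufficiently large finite extension of $F$. Let $T_{\mathbf f}=M(\mathbf f)^*\otimes\Lambda_{\mathbf f}$ be Hida's representation, as in [KLZ2, §7].

As in [BL], we assume that $N_f$, $D_K$ and $\mathbf N\mathfrak f$ are pairwise coprime and that $\mathbf f$ is $p$-distinguished. We also assume:

> **(Im)** The image of $G_{\mathbb Q}$ on $T_{\mathbf f}$ contains a conjugate of $\mathrm{SL}_2(\mathbb Z_p)$.

By [Ma], (Im) follows from the hypothesis of [BL] that $p\ge7$ and the residual image contains $\mathrm{SL}_2(\mathbb F_p)$.

The module $T_{\mathbf f}$ is free of rank two. It has a $G_{\mathbb Q_p}$-stable line $T^+_{\mathbf f}$ whose quotient $T_{\mathbf f}^-$ is free and unramified. Arithmetic Frobenius acts on $T_{\mathbf f}^-$ by the $U_p$-eigenvalue $\alpha_{\mathbf f}$. Put
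$$R=\Lambda_{\mathbf f}[[\Gamma_K]],\qquad \xi(\sigma)=\chi(\sigma)[\sigma]^{-1},\qquad \mathbb T=T_{\mathbf f}\otimes_{\Lambda_{\mathbf f}}R(\xi).$$
Let $\Sigma$ be a finite set of places of $K$ containing those dividing $pN_f\mathfrak f\infty$. We write
$$X(\mathbb T)=\widetilde H^2_{\rm f}(G_{K,\Sigma},\mathbb T;\Delta_{\rm Gr})$$
for Nekovář's extended Selmer group [Ne], with unramified conditions away from $p$ and the condition $\mathbb T^+$ at $p$.

By a *crystalline member* of $\mathbf f$ we mean a newform $f$ of level $N_f$ whose ordinary stabilisation is a specialisation of $\mathbf f$. Let $L_p(f,g,s)$ be Hida's $p$-adic Rankin–Selberg $L$-function, normalised as in [KLZ2, §2.7]. Let $H_{\mathbf f}$ be the congruence divisor of $\mathbf f$.

Hida's construction, applied to the universal $p$-depleted theta series, gives an element $L_p=L_p^{\rm RS}(\mathbf f_{/K}\otimes\chi)\in R$. See [Hi] and [BL, Appendix B]; the direct construction at the end of that appendix applies to every $\chi$. Suppose that a specialisation $x$ of $R$ sends $\mathbf f$ to a crystalline member $f$ and $\xi$ to $\hat\psi\nu^{-1}$. Here $\psi$ is a Hecke character of type $k+1\geq0$ (see §1.5), and $\nu$ factors through the cyclotomic $\mathbb Z_p$-extension. Then
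$$x(L_p)=H_{\mathbf f}(f)\,L_p(f,\theta(\psi),1+\nu).\tag{1.1}$$
Critical values in the region of absolute convergence show that $L_p\ne0$. Since $L_p$ and $X(\mathbb T)$ are attached to the same representation, no involution appears in our statements.

### 1.3. A summary of our results

**Theorem A.** *The $R$-module $X(\mathbb T)$ is torsion, and*
$$L_p^{\rm RS}(\mathbf f_{/K}\otimes\chi)\in\mathrm{char}_R\,X(\mathbb T).$$

The descent to the anticyclotomic tower in [BL, §5.3] uses $(\mathbf{Bdd}_{s(\psi)})$ only through this containment.

**Theorem B.** *Let $E/\mathbb Q$ be an elliptic curve of conductor prime to $D_K$. Let $p\ge7$ be a prime of good ordinary reduction, inert in $K$, such that $G_{\mathbb Q}\to\mathrm{Aut}\,E[p]$ is surjective. Let $\mathbf f$ be the Hida family through $E$, and take $\chi=\mathbb 1$.*

*i) We have $\mathrm{char}_R\,X(\mathbb T)=(L_p)$ in $R$.*

*ii) The Pontryagin dual of $\mathrm{Sel}_{p^\infty}(E/K_\infty)$ is torsion. Its characteristic ideal in $\mathcal O[[\Gamma_K]]$ is generated by the specialisation $L_p(E/K)$ of $L_p$.*

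For $\chi\neq\mathbb 1$ we do not prove the divisibility opposite to Theorem A. Remark 6.1 reduces it to a statement at a single point.

### 1.4. The strategy and layout

In §2 we show that the Betti classes of theta series of all weights are the Taylor coefficients of one integral power series on a Lubin–Tate group. In §3 we identify an eigenspace of the trace operator on such series with local Galois cohomology. In §4 we cup the series with Siegel units. The resulting class lies in that eigenspace, so it defines a map from local to global cohomology. The composite of this map with localisation is multiplication by $L_p$. In §5 we apply Kolyvagin's argument at every point of $\mathrm{Spec}\,R[1/p]$ and prove Theorem A. Theorem B is deduced in §6.

Several ideas come from earlier work.

- Expanding Eisenstein–Kronecker series on a formal group goes back to Coates–Wiles and Katz.
- The link between completed cohomology and a trace operator is suggested by Colmez's Kirillov model. Restriction of étale classes to a neighbourhood of a cusp is used in [CW] and [BSV].
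- Maps from local to global cohomology are what Perrin-Riou's theory of higher rank Euler systems predicts; compare [BL, §3.2].
- The argument in §5 is a variant of Büyükboduk's locally restricted Euler system argument.

### 1.5. Notation

We fix $K\subset\mathbb C$ and an isomorphism of $\mathbb C$ with $C=\mathbb C_p$. We put $e(u)=e^{2\pi iu}$ and trivialise $\mathbb Z_p(1)$ by $(e(p^{-n}))_n$. The corresponding period is $t\in B_{\rm dR}$. Frobenius elements are arithmetic. The symbol $\pm$ denotes a sign that comes from conventions and depends at most on the weights modulo $4$. Modular curves of level less than $5$ are understood as stacks.

A Hecke character $\psi$ *of type $k+1$* has conductor prime to $p$ and satisfies $\psi((\lambda))=\lambda^{k+1}$ for $\lambda\equiv1$ modulo the conductor. Its Galois character is defined by $\hat\psi(\mathrm{Fr}_{\mathfrak q})=\psi(\mathfrak q)$. Its theta series $\theta(\psi)$ has weight $k+2$, and is an Eisenstein series if $\psi=\psi^c$. For $k\ge0$ and $g=\theta(\psi)$, the dual of Deligne's representation is $V_g^*\cong\mathrm{Ind}_{K}^{\mathbb Q}\hat\psi$.

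If $M=\varprojlim M_i$ is a countable limit of finite $\mathcal O$-modules, we put $M_C=\varprojlim M_i\otimes_{\mathcal O}\mathcal O_C$. This functor is exact and faithful. It commutes with the cohomology of $G_F$ and $G_{K,\Sigma}$, because these groups have finite cohomology on finite modules.

## 2. Construction of the theta classes

### 2.1. The formal group and the modular tower

Let $\mathcal G$ be the Lubin–Tate group over $\mathcal O_F$ with $[p](X)=pX+X^{p^2}$. Let $z=z(X)$ be its logarithm and $F_\infty$ its torsion field. The Lubin–Tate character $\chi_{\rm LT}$ identifies the inertia subgroup $I\subset G_F^{\rm ab}$ with $\mathcal O_F^\times$. Let $\phi\in G_F^{\rm ab}$ be the Frobenius element fixing $F_\infty$. For $\psi$ of type $k+1$, class field theory gives
$$\hat\psi|_I=\chi_{\rm LT}^{k+1},\qquad \hat\psi(\phi)=p^{-k-1}\psi(p).\tag{2.1}$$

Put $\mathcal A=X^{-1}\mathcal O_F[[X]]\,dX$, with $I$ acting by pullback. Let $\partial_k$ denote the coefficient of $z^k\,dz$, so that $\partial_k\circ[u]^*=u^{k+1}\partial_k$. The trace along $[p]$ is an operator $\mathsf U$ on $\mathcal A$, characterised by
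$$\mathsf U(h\,dz)=h_1\,dz,\qquad h_1([p]X)=\frac1p\sum_{y\in\mathcal G[p]}h(X\oplus y).$$

Let $A=\mathbb C/\mathcal O_K$, with coordinate $w$. It has good reduction over $\mathcal O_C$. We fix an isomorphism of its formal $\mathcal O_F$-module with $\mathcal G$, and define $\Omega$ by $dz=\Omega\,dw$. The torsion of $\mathcal G$ is then $F/\mathcal O_F$. By Cartier duality there is $\Omega_p\in C^\times$ such that, for $\lambda\in\mathcal O_F$, the series $\exp(\lambda\Omega_pz)$ lies in $\mathcal O_C[[X]]$ and has value $e(\mathrm{Tr}\,\lambda y)$ at $y\in F/\mathcal O_F$.

We use the following fact repeatedly.

> **(Z)** A power series over $C$ with bounded coefficients that vanishes at all non-zero torsion points of $\mathcal G$ is zero.

Indeed, the valuations of the non-zero roots of a non-zero bounded series have finite sum. The points of exact order $p^n$ contribute $1$ to this sum for every $n$.

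Fix $N$ prime to $p$ and put $Y_r=Y_1(Np^r)$, uniformised by $\tau\mapsto(\mathbb C/(\mathbb Z\tau+\mathbb Z),1/Np^r)$. Put
$$\mathbf H=\varprojlim_r H_1(Y_r(\mathbb C),\mathbb Z_p).$$
This is a $G_{\mathbb Q}$-module. The maps $Y_{r+1}\to Y_r$, $\tau\mapsto p\tau$, induce an endomorphism $\mathsf V$ of $\mathbf H$.

Let $\mathscr H$ be the Tate module of the universal elliptic curve. On $Y_r$ the sheaf $\mathscr H/p^r$ has the canonical section $1/p^r$. Evaluation on its $k$-th power gives a Galois equivariant map
$$H^1(Y_0(\mathbb C),\mathrm{Sym}^k\mathscr H^\vee)\otimes C\longrightarrow\mathrm{Hom}_{\rm cts}(\mathbf H,C),$$
which is the transpose of the moment map of [KLZ2].

For a cusp form $g$ of weight $k+2$ and level $N$, let $\omega_g$ be the differential with $q$-expansion $g$. We write $[g]$ for its Betti class, and also for the image of that class under the map above. Let $h\in\mathbf H$, and choose $\gamma_r\in\Gamma_1(Np^r)$ representing $h$ in $H_1(Y_r(\mathbb C),\mathbb Z/p^r)$. Then
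$$[g](h)=\lim_r\,(2\pi i)^{k+1}\int_\infty^{\gamma_r\infty}g(\tau)\,d\tau\quad\text{in }C.\tag{2.2}$$
In weight two the same definition and formula apply at any level $Np^n$.

### 2.2. Integrality

Let $\mathfrak m$ be an ideal with $|D_K|\mathbf N\mathfrak m$ dividing $N$. Let $\mathfrak a$ be an integral ideal prime to $p\mathfrak m$, and let $\lambda_0\in(\mathcal O_K/\mathfrak m)^\times$. Let $\varphi=\varphi_{\mathfrak a,\lambda_0}$ be the characteristic function of $\{\lambda\in\mathfrak a:\lambda\equiv\lambda_0\bmod\mathfrak m\}$. Put $\upsilon=1/\mathbf N\mathfrak a$ and $Q(\lambda)=\upsilon\lambda\bar\lambda$. For $y\in F/\mathcal O_F$ define
$$\varphi_y(\lambda)=\varphi(\lambda)e(\mathrm{Tr}\,\lambda y),\qquad\theta^k_\varphi(\tau)=\sum_\lambda\varphi(\lambda)\lambda^{k+1}e(Q(\lambda)\tau).$$
By Hecke's theorem, $\theta^k_\varphi$ has weight $k+2$ and level $\Gamma_1(N)$ for $k\ge-1$, and it is cuspidal for $k\ge0$. Likewise $\theta^0_{\varphi_y}$ is a cusp form of level $\Gamma_1(Np^{2n})$ if $p^ny=0$.

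**Definition 2.1.** Let $\Phi_\varphi:\mathbf H\to C[[X]]\,dX$ be the map
$$\Phi_\varphi=\sum_{k\ge0}\Omega^{-k-1}[\theta_\varphi^k]\,\frac{z^k}{k!}\,dz .$$
Each coefficient in $X$ is a continuous homomorphism on $\mathbf H$.

**Theorem 2.2.**

*i) $\Phi_\varphi$ takes values in $\mathcal O_C[[X]]\,dX$.*

*ii) The value of $\Phi_\varphi/dz$ at a torsion point $y\neq0$ is $\Omega^{-1}[\theta^0_{\varphi_y}]$.*

*iii) $\mathsf U\circ\Phi_\varphi=\Phi_{\varphi'}\circ\mathsf V^2$, where $\varphi'=\varphi_{\mathfrak a,\lambda_0/p}$.*

*Proof.* Call a function $K\to\mathcal O_C$ *tame* if it is supported on $M^{-1}\mathcal O_K$ and invariant under $M\mathcal O_K$, for some integer $M$ prime to $p$. Choose such an $M$ for $\varphi$. Poisson summation gives $\theta_\varphi^k(-1/\tau)=\tau^{k+2}\theta^k_{\hat\varphi}(\tau)$ for all $k\geq-1$. Here $\hat\varphi$ is supported on $(\upsilon M\sqrt{D_K})^{-1}\mathcal O_K$, where it is given by
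$$\hat\varphi(\lambda')=\frac{-i}{\upsilon M^2\sqrt{|D_K|}}\sum_{\lambda\bmod M}\varphi(\lambda)\,e(-\upsilon\,\mathrm{Tr}\,\lambda\bar\lambda').$$
Thus $\hat\varphi$ is tame and independent of $k$. Represent $y$ by an element of $p^{-n}\mathcal O_K$. The transform of $\varphi_y$ is then $\hat\varphi(\lambda-\bar y/\upsilon)$.

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_1(Np^r)$ with $r\ge1$, put
$$F_\gamma(w)=\sum_\lambda\hat\varphi(\lambda)\left(\frac{e(-cQ(\lambda)/a)}{aw+\upsilon\bar\lambda}-\frac1{w+\upsilon\bar\lambda}\right).$$
All such sums are defined by Hecke's analytic continuation; see [We].

*Step 1: $F_\gamma$ is an elliptic function.* Since $a$ is prime to $p$, we have $F_\gamma=\sum_\rho m(\rho)/(w-\rho)$ for a tame function $m$. Let $\mathrm{av}$ denote the sum of the values of a tame function per unit area. Put $\varphi_1(\lambda)=\hat\varphi(\lambda)e(-cQ(\lambda)/a)$. Then
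$$\mathrm{av}(m)=\upsilon^{-2}\big(a\,\mathrm{av}(\varphi_1)-\mathrm{av}(\hat\varphi)\big).$$
The weight one form $\vartheta=\theta^{-1}_{\hat\varphi}$ is invariant under $\left(\begin{smallmatrix}d&-c\\-b&a\end{smallmatrix}\right)$. This says that
$$\vartheta\Big(-\frac ca+\frac{\tau}{a(a-b\tau)}\Big)=(a-b\tau)\,\vartheta(\tau).$$
Let $\tau\to0$ along the imaginary axis and compare the coefficients of $1/\tau$. We get $a^2\mathrm{av}(\varphi_1)=a\,\mathrm{av}(\hat\varphi)$, so $\mathrm{av}(m)=0$.

Choose $M'$ prime to $p$ such that $m$ is invariant under $M'\mathcal O_K$. Let $E_1$ be the weight one Eisenstein–Kronecker series of this lattice. Since the values of $m$ modulo the lattice sum to zero,
$$F_\gamma(w)=\sum_{\rho\in K/M'\mathcal O_K}m(\rho)\big(E_1(w-\rho)-E_1(w)\big).$$
Each $\rho$ that occurs has order $n_\rho$ prime to $p$. We have
$$\big(E_1(w-\rho)-E_1(w)\big)\,dw=n_\rho^{-1}\,d\log h_\rho,$$
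where $h_\rho$ is an elliptic function with divisor $n_\rho(\rho)-n_\rho(0)$.

*Step 2: $F_\gamma\,dw$ is integral.* The isogeny $\mathbb C/M'\mathcal O_K\to A$ identifies the formal groups. A point $\rho\neq0$ of order prime to $p$ does not reduce to the origin. Hence a suitable scalar multiple of $h_\rho$ has its expansion in $X^{-n_\rho}\mathcal O_C[[X]]^\times$. It follows that
$$F_\gamma\,dw\in X^{-1}\mathcal O_C[[X]]\,dX.\tag{2.3}$$

*Step 3: Taylor coefficients.* For $k\ge0$ put
$$J^k_\gamma(\varphi)=(2\pi i)^{k+1}\left(\int_\infty^0\theta^k_\varphi\,d\tau+\int_0^{\gamma\infty}\theta^k_\varphi\cdot(a-c\tau)^k\,d\tau\right).$$
The substitution $\tau\mapsto-1/\tau$ turns the bracket into
$$\int_0^\infty\theta^k_{\hat\varphi}\,\tau^k\,d\tau-\int_{-c/a}^\infty\theta^k_{\hat\varphi}\cdot(a\tau+c)^k\,d\tau .$$
Computing these Mellin transforms gives
$$J^k_\gamma(\varphi)=(-1)^kk!\sum_{\lambda\ne0}\hat\varphi(\lambda)\,\frac{a^ke(-cQ(\lambda)/a)-1}{(\upsilon\bar\lambda)^{k+1}}.\tag{2.4}$$
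The Laurent expansion of $F_\gamma$ is therefore
$$F_\gamma(w)=\frac{\hat\varphi(0)(a^{-1}-1)}{w}+\sum_{k\ge0}J^k_\gamma(\varphi)\frac{w^k}{k!}.$$

Consider the integrals of $\theta^k_\varphi\,P\,d\tau$ between cusps, for $P\in\mathbb Z[\tau]$ of degree at most $k$. They generate a finitely generated group, which is bounded in $C$. Moreover $(a-c\tau)^k\equiv1\pmod{p^r}$. So if $\gamma_r$ represents $h$ as in (2.2), then $J^k_{\gamma_r}(\varphi)\to[\theta^k_\varphi](h)$. The residue of $F_{\gamma_r}$ tends to zero.

Each coefficient in $X$ is a fixed linear combination of finitely many coefficients in $w$. Hence $F_{\gamma_r}dw\to\Phi_\varphi(h)$ coefficient by coefficient. Now (i) follows from (2.3).

*Step 4: torsion points.* Let $p^ny=0$ and $r\ge2n$. Represent $y$ in $p^{-n}M'\mathcal O_K$, with $M'$ prime to $p$ and sufficiently divisible. In the first term of $F_\gamma(y)$ substitute $\lambda'=\lambda+a\bar y/\upsilon$. In the second substitute $\lambda'=\lambda+\bar y/\upsilon$.

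Since $a\equiv1$ and $c\equiv0$ modulo $p^{2n}$, we have $\hat\varphi(\lambda)=\hat\varphi(\lambda'-\bar y/\upsilon)$ in both terms. In the first we also have $e(-cQ(\lambda)/a)=e(-cQ(\lambda')/a)$. Formula (2.4) for $\varphi_y$ gives
$$F_\gamma(y)=J^0_\gamma(\varphi_y)=2\pi i\int_\infty^{\gamma\infty}\theta^0_{\varphi_y}\,d\tau .$$
The uniform bound (2.3) lets us pass to the limit, which proves (ii).

Finally, orthogonality of characters gives
$$\frac1p\sum_{y'\in\mathcal G[p]}\theta^0_{\varphi_{y+y'}}(\tau)=p^2\,\theta^0_{\varphi'_{py}}(p^2\tau).$$
By (ii), the two sides of (iii) agree at every torsion point $py\ne0$. They are equal by (Z). ∎

### 2.3. Galois action and $p$-adic periods

We recall the Hodge–Tate decomposition for modular forms [Fa], in the form given by the comparison theorems with coefficients [Sc, DLLZ]. The space $H^1(Y_{r,C},\mathrm{Sym}^k\mathscr H^\vee)\otimes C$ is the sum of a part of type $C$ and a part of type $C(-k-1)$. There is a map $\mathrm{HT}$ to modular forms of weight $k+2$ which kills the first part and is an isomorphism on the second. It has the following properties.

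- The image of $\omega_g$ in $\mathrm{gr}^{k+1}B_{\rm dR}\otimes H^1$ is $\pm t^{k+1}v$, where $v$ lies in the second part and $\mathrm{HT}(v)=g$.
- The map is induced by the Hodge–Tate map of the universal elliptic curve, followed by $d\log$.
- For $k=0$ it is functorial for morphisms of curves. On an elliptic curve with good reduction it is given by Cartier duality.

We make the second property explicit. The Tate curve with the points $e(1/Np^r)$ gives compatible maps from the circle $\mathsf S=\{|q|=|p|\}$ to the curves $Y_r$. Kummer theory gives
$$H^1(\mathsf S,\mu_{p^n})=\mathcal O(\mathsf S)^\times/p^n\xrightarrow{\ q\frac{d}{dq}\log\ }\mathcal O^+(\mathsf S)/p^n .$$
In the limit we obtain a bounded $C$-linear map $\mathcal W:\mathrm{Hom}_{\rm cts}(\mathbf H,C)\to\mathcal O(\mathsf S)$. The Hodge–Tate map of the Tate curve is evaluation on $T_p\mu_{p^\infty}$, which is spanned by the canonical section. Hence $\mathcal W(v)$ is the $q$-expansion of $\pm\mathrm{HT}(v)$, for a class $v$ of any weight.

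On $A$, the Betti class $[dw]$ is the inclusion $T_pA=\mathcal O_F\subset C$. Let $\overline{[dw]}$ be its conjugate. Cartier duality sends $\mathrm{Tr}(\lambda\,\cdot)$ to $\pm\lambda\Omega_p\,dz$ for every $\lambda\in\mathcal O_F$. Therefore
$$\mathrm{HT}[dw]=\pm\Omega_p\,dz,\qquad\mathrm{HT}\,\overline{[dw]}=0.\tag{2.5}$$
Put $t_{\mathcal G}=t/\Omega_p\in\mathrm{gr}^1B_{\rm dR}$, so that $dz=\pm t_{\mathcal G}[dw]$.

**Proposition 2.3.** *Let $\psi$ have type $k+1\ge1$. Put $g=\theta(\psi)$ and $\gamma_g=\Omega^{-k-1}[g]$. Then $\gamma_g$ is a $G_K$-equivariant map $V_g^*\to C(\hat\psi)$, and*
$$\omega_g=\pm\,t_{\mathcal G}^{k+1}\gamma_g\quad\text{in }\mathrm{gr}^{k+1}B_{\rm dR}\otimes V_g .$$

*Proof.* Let $\sigma\in G_{\mathbb Q_p}\smallsetminus G_F$ act on classes through their coefficients in $C$. The abelian variety of a weight two form with CM by $K$ is isogenous over $\mathbb C$ to a power of $A$ [Sh]. So the differential of $\theta^0_{\varphi_y}$ is a linear combination of pullbacks of $dw$ along maps to $A$. By (2.5),
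$$\mathcal W\big(\Omega^{-1}[\theta^0_{\varphi_y}]\big)=\pm\Omega_p\,\theta^0_{\varphi_y}(q),\qquad\mathcal W\big(\sigma(\Omega^{-1}[\theta^0_{\varphi_y}])\big)=0 .$$
Apply $\mathcal W$ to the coefficients of $\Phi_\varphi/dz$ and of its $\sigma$-conjugate. Theorem 2.2 and (Z), applied to each power of $q$, give
$$\mathcal W(\Phi_\varphi/dz)=\pm\Omega_p\sum_\lambda\varphi(\lambda)\,\lambda\exp(\lambda\Omega_pz)\,q^{Q(\lambda)},\qquad\mathcal W(\sigma\Phi_\varphi/dz)=0 .$$
Take the coefficient of $z^k$. Since $g$ is a linear combination of the forms $\theta_\varphi^k$, we obtain
$$\mathrm{HT}(\gamma_g)=\pm\Omega_p^{k+1}g,\qquad\mathrm{HT}(\sigma\gamma_g)=0 .$$

The class $\gamma_g$ lies in the Hecke eigenspace $V_g\otimes C$. This is the sum of two $G_K$-eigenlines $\ell_1,\ell_2$, with characters $\hat\psi^{-1}$ and $(\hat\psi^c)^{-1}$. By (2.1), $\ell_1$ and $\sigma\ell_2$ have type $C(-k-1)$, while $\ell_2$ and $\sigma\ell_1$ have type $C$. The second equation thus gives $\gamma_g\in\ell_1$. The first then gives the formula for $\omega_g$. ∎

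## 3. Construction of the Coleman map

Let $\mathfrak n$ be a squarefree product of split primes not dividing $N_f\mathbf N\mathfrak f$. Let $K(\mathfrak n)$ be the compositum of the maximal $p$-extensions of $K$ inside the Hilbert class field and inside the ray class fields modulo the primes dividing $\mathfrak n$. Put
$$G_{\mathfrak n}=\mathrm{Gal}(K(\mathfrak n)K_\infty/K),\qquad R_{\mathfrak n}=\Lambda_{\mathbf f}[[G_{\mathfrak n}]],$$
and define $\xi$ and $\mathbb T_{\mathfrak n}$ as in §1.2. Let $\mathcal N$ be the set of those $\mathfrak n$ which are prime to $\bar{\mathfrak n}$.

Fix a basis of $T^-_{\mathbf f}$. Then $\mathbb T_{\mathfrak n}^-=R_{\mathfrak n}(\delta)$, where $\delta|_I=\xi|_I$ and $\delta(\phi)=\alpha_{\mathbf f}^2\xi(\phi)$. Put
$$\mathcal M_{\mathfrak n}=H^1(F,R_{\mathfrak n}(\delta)),\qquad\mathcal Y_{\mathfrak n}=H^1(F,R_{\mathfrak n}(\delta^{-1})(1)),\qquad\mathcal X_{\mathfrak n}=R_{\mathfrak n}\,\widehat\otimes_{\mathcal O_F[[I]]}\,\mathcal A,$$
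where $I$ maps to $R_{\mathfrak n}^\times$ by $\xi$. Local duality gives a pairing $\langle\ ,\ \rangle:\mathcal M_{\mathfrak n}\times\mathcal Y_{\mathfrak n}\to R_{\mathfrak n}$.

Fix an infinite set of crystalline members of $\mathbf f$ whose weights $\kappa+2>2$ are congruent modulo $4$. Finitely many of them may be discarded at any stage. An $\mathcal O$-algebra map $x:R_{\mathfrak n}\to\overline{\mathbb Z}_p$ is *geometric* if it sends $\mathbf f$ to one of these forms $f$, and $\xi$ to $\hat\psi$ for some $\psi$ of type $k+1\ge1$.

The class of $k$ modulo $p^2-1$ is determined by $\chi$, so our signs do not depend on $x$. We write $\alpha,\beta$ for the unit and non-unit Hecke roots of $f$ at $p$, and put
$$\mathcal E_1(x)=1-\frac1{\alpha^2\psi(p)},\qquad\mathcal E_2(x)=1-\frac{\beta^2\psi(p)}{p^2}.$$
Both are non-zero, as their complex absolute values show. By (2.1), $\partial_x=x\otimes\partial_k$ is a well-defined functional on $\mathcal X_{\mathfrak n}$.

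**Lemma 3.1.** *The functionals $\partial_x$, for geometric $x$, are jointly injective on $\mathcal X_{\mathfrak n}$ and on $\mathcal X_{\mathfrak n,C}$.*

*Proof.* The group $1+p\mathcal O_F$ embeds in $G_{\mathfrak n}$ with finite index. So $\mathcal X_{\mathfrak n}$ is a direct sum, over the cosets, of copies of $\Lambda_{\mathbf f}\widehat\otimes\mathcal A^\chi$. Here $\mathcal A^\chi$ is the $\chi$-eigenspace for $\mu_{p^2-1}\subset I$.

For fixed $f$ and $k$, the possible $x$ form a torsor under the characters of the finite quotient. By Fourier inversion it suffices to treat one summand. The $\partial_k$ with $k$ in the other classes modulo $p^2-1$ vanish on $\mathcal A^\chi$. A bounded series killed by all $\partial_k$ with $k\ge0$ is a multiple of $dz/z$. It must then be zero, because $z$ has zeros in the punctured disc. We conclude by the Zariski density of the forms $f$. The assertion over $C$ follows by exactness. ∎

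Let $V_x^-$ be the specialisation of $\mathbb T_{\mathfrak n}^-$ at $x$, with $p$ inverted, and let $e_x^*$ be the dual of its basis. For $y'\in\mathcal Y_{\mathfrak n}$, the element $\exp^*(y'_x)$ lies in $\mathrm{Fil}^1D_{\rm dR}((V_x^-)^*)$. This line embeds in $\mathrm{gr}^{k+1}B_{\rm dR}\otimes(V_x^-)^*$.

**Proposition 3.2.** *There are $R_{\mathfrak n,C}$-linear isomorphisms*
$$\mathrm{Col}:\mathcal Y_{\mathfrak n,C}\xrightarrow{\ \sim\ }(\mathcal X_{\mathfrak n,C})^{\mathsf U=\delta(\phi)},$$
*compatible as $\mathfrak n$ varies, such that for every geometric $x$*
$$\exp^*(y'_x)=\pm\,\mathcal E_1(x)\,\partial_x(\mathrm{Col}\,y')\cdot t_{\mathcal G}^{k+1}e_x^* .$$

*Proof.* Let $F'/F$ be finite unramified with residue field $k'$. Put $\mathcal U'=H^1_{\rm Iw}(F'F_\infty,\mathbb Z_p(1))$. By Coleman's theory [Co], $\mathcal U'$ is the $p$-adic completion of $k'((X))^\times$, and so is torsion-free. The Coleman series $g_u$ satisfy $\mathsf U(d\log g_u)=\phi(d\log g_u)$, where $\phi$ acts on coefficients. For a finite $\mathcal O_F$-module $M$ we obtain an equivariant map
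$$d\log:\mathcal U'\otimes_{\mathbb Z_p}M\longrightarrow(\mathcal A\otimes_{\mathcal O_F}\mathcal O_{F'}\otimes_{\mathcal O_F}M)^{\mathsf U=\phi}.\tag{3.1}$$

We claim that it is bijective. Modulo $p$, the map $d\log$ identifies $k'((X))^\times/p$ with the fixed space of the Cartier operator $\mathcal C$. Since $[p](X)\equiv X^{p^2}$, the operator $\phi^{-1}\mathsf U$ reduces to $\mathcal C^2$. Galois descent for $\mathbb F_{p^2}/\mathbb F_p$ then proves the claim for $M=\mathbb F_{p^2}$. The source of (3.1) is exact in $M$ and the target is left exact. The general case follows by induction on the length of $M$.

The image $\bar\phi$ of $\phi$ in $G_{\mathfrak n}$ has finite order, because $\phi$ is the local Artin symbol of the global element $p$. Put $R_0=\Lambda_{\mathbf f}[\langle\bar\phi\rangle]$. Let $M$ be a finite quotient of $R_0$, with the unramified action in which $\phi$ acts by $\delta(\phi)^{-1}$. Choose $F'$ trivialising $M$ and take $\mathrm{Gal}(F'/F)$-invariants in (3.1). Iwasawa cohomology vanishes in degree zero, so we obtain
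$$H^1_{\rm Iw}(F_\infty,M(1))\cong(\mathcal A\otimes D(M))^{\mathsf U=\delta(\phi)},\qquad D(M)=(\mathcal O_{F'}\otimes_{\mathcal O_F}M)^{G_F}.$$
The inclusion $\mathcal O_{F'}\subset\mathcal O_C$ identifies $D(M)_C$ with $M_C$. Pass to the limit over $M$, and extend scalars along $R_0[[I]]\to R_{\mathfrak n}$. This algebra is finite projective, because $(1+p\mathcal O_F)\times\langle\bar\phi\rangle$ is open in $G_{\mathfrak n}$. Shapiro's lemma now gives $\mathrm{Col}$.

Kato's explicit reciprocity law [Ka1, II, Theorem 2.1.7], traced down to $F'$, says the following. For $u\in\mathcal U'$ and $k\ge0$, the twist of $u$ in $H^1(F',F(\chi_{\rm LT}^{-k-1})(1))$ has dual exponential
$$\pm(1-p^{-k-1}\phi^{-1})\,\partial_k(d\log g_u)\cdot(dz)^{\otimes(k+1)} .$$
The formula for units implies it for all $u$, on applying $\sigma-1$ with $\sigma\in I$ of infinite order. On $D(M)$, the Frobenius of $\mathcal O_{F'}$ acts by $\delta(\phi)$. By (2.1) we have $p^{k+1}x(\delta(\phi))=\alpha^2\psi(p)$. This gives the asserted formula. ∎

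## 4. Beilinson–Flach elements and $p$-adic $L$-functions

Fix a prime $c_0$ that is inert in $K$ and congruent to $1$ modulo $pN_f$ and modulo the conductor of $\chi$. Put
$$\mathcal C_0=c_0^2\Big(1+\det(\mathrm{Fr}_{c_0}\mid T_{\mathbf f})^{-1}\xi(\mathrm{Fr}_{c_0\mathcal O_K})^{-1}\Big)\in R_{\mathfrak n}.$$
It reduces to $2$ modulo the maximal ideal, so it is a unit. For a split prime $\mathfrak q\nmid N_f\mathfrak f\mathfrak n$ put
$$P_{\mathfrak q}=\det(1-\mathbf N\mathfrak q^{-1}\mathrm{Fr}_{\mathfrak q}\mid\mathbb T_{\mathfrak n}).$$

### 4.1. A class in the homology of the tower

Let $N$ be a multiple of $N_f$, and let $u_r={}_{c_0}g_{0,1/Np^r}$ be the Siegel unit on $Y_r$. These units are norm compatible for $r\ge1$.

Let $M$ be a finite Galois quotient of $H_1(Y_r(\mathbb C),\mathbb Z_p)$. The quotient map is an invariant class in $H^1(Y_{r,\overline{\mathbb Q}},M)$. It lifts to a class $\tilde s$ on $Y_r$ over $\mathbb Z[1/Np]$, because a tangential base point at a rational cusp splits the fundamental group. As $Y_r$ is an affine curve, the Hochschild–Serre spectral sequence sends $\tilde s\cup u_r$ to
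$$H^1\big(\mathbb Z[1/Np],\,H^1(Y_{r,\overline{\mathbb Q}},\mathbb Z_p(1))\otimes M\big).$$
Push the first factor forward to tame level $N_f$, and project it to a finite quotient of $T_{\mathbf f}$.

The result does not depend on the lift. Indeed, two lifts differ by a class from the base, and the geometric class of $u_r$ is Galois invariant, so it vanishes in quotients of $T_{\mathbf f}$ by (Im). By the projection formula these classes are compatible in $r$ and $M$. They define
$$\mathcal Z_N\in H^1(\mathbb Z[1/Np],T_{\mathbf f}\,\widehat\otimes\,\mathbf H).$$

**Lemma 4.1.** $(1\otimes\mathsf V)\mathcal Z_N=\alpha_{\mathbf f}\mathcal Z_N$.

*Proof.* Let $Y'$ be the curve of level $\Gamma_1(Np^r)\cap\Gamma_0(p^{r+1})$. Let $\pi_1,\pi_2:Y'\to Y_r$ be induced by $\tau\mapsto\tau$ and $\tau\mapsto p\tau$. By the distribution relation [Ka2, §2], the norm of $u_{r+1}$ to $Y'$ is $\pi_2^*u_r$. So $(1\otimes\mathsf V)\mathcal Z_N$ is represented by $\pi_{1*}\pi_2^*(\tilde s\cup u_r)$. The correspondence $\pi_{1*}\pi_2^*=U_p'$ acts on $T_{\mathbf f}$ by $\alpha_{\mathbf f}$. ∎

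### 4.2. Results of Kings–Loeffler–Zerbes

Let $x$ be geometric and $g=\theta(\psi)$. Let
$$\mathrm{Eis}^{f,g}\in H^1(\mathbb Q,V_f^*\otimes V_g^*)$$
be the Rankin–Eisenstein class with twisting parameter $j=0$, at the product of the levels of $f$ and $g$. We identify $V_f^*$ with the specialisation of $T_{\mathbf f}[1/p]$ by the $p$-stabilisation map. Let $\eta_f\in D_{\rm cris}(V_f)$ be the Frobenius eigenvector of eigenvalue $\alpha$ that pairs to $1$ with $\omega_{f^*}$. We omit Gauss sums from both $\eta_f$ and $\omega_g$. Put $\mathcal E_f=(1-\beta/\alpha)(1-\beta/p\alpha)$.

We use four results.

**(K1)** [KLZ2, §§4–5]. The $n$-th moment of $(u_r)_r$ is the Eisenstein class $\mathrm{Eis}^n$ of level $Np$, multiplied by $c_0^2-c_0^{-n}\langle c_0\rangle$. The Rankin–Eisenstein class is the push-forward of $\mathrm{Eis}^{\kappa+k}$ along the diagonal, so it is the kernel of cup product with $\mathrm{Eis}^{\kappa+k}$. Hence the $(\kappa,k)$-moment of $\mathcal Z_N$, paired with cuspidal classes, is the Rankin–Eisenstein class of level $Np$ times this factor. On the $(f,g)$-part the factor is $x(\mathcal C_0)$.

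**(K2)** [KLZ2, §5.7]. Let $h,h'$ be eigenforms and $\ell$ a prime not dividing the level. Let $a,a'$ be the Hecke roots of $h$ at $\ell$, and $b$ a Hecke root of $h'$. Multiplying the level by $\ell$ and replacing $h'$ by $h'(\tau)-b\,h'(\ell\tau)$ multiplies the Rankin–Eisenstein class by
$$(1-ab/\ell)(1-a'b/\ell).$$

The relation in *loc. cit.* stabilises both forms. The version above is a linear combination of its two instances when $a\ne a'$. We apply it with $h=g$ at $\ell=p$, where $a=-a'$, and with $h=f$ at $\ell\mid\mathbf N\mathfrak n$. In the second case the discriminant of the Hecke polynomial is a non-zero element of $\Lambda_{\mathbf f}$, since it is non-zero in weight two [CE]. So $a\ne a'$ after discarding finitely many $f$.

**(K3)** [KLZ1, Theorem 6.5.9]. The class $\mathrm{Eis}^{f,g}$ is crystalline at $p$, and
$$\langle\log\mathrm{Eis}^{f,g},\eta_f\otimes\omega_g\rangle=\pm\,k!\,\frac{\mathcal E_f}{\mathcal E_1(x)\mathcal E_2(x)}\,L_p(f,g,1).$$
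Only $f$ is required to be ordinary.

**(K4)** [KLZ2, Proposition 10.1.1]. Ohta's isomorphism gives a surjection $\eta_{\mathbf f}$ from the Dieudonné module of $T_{\mathbf f}^-$ onto $H_{\mathbf f}^{-1}\Lambda_{\mathbf f}$. Up to a unit of $\Lambda_{\mathbf f}$, it interpolates $\mathcal E_f^{-1}\eta_f$. So there is a unit $u\in\Lambda_{\mathbf f,C}$ such that, for every crystalline member $f$, the dual basis $e_f^*$ of the specialisation of $T^-_{\mathbf f}$ satisfies
$$e_f^*=u(f)\,H_{\mathbf f}(f)\,\mathcal E_f^{-1}\,\eta_f\quad\text{in }C\otimes V_f .$$

### 4.3. The Euler system

Let $\mathrm{loc}^-$ denote localisation at $p$ followed by projection to $\mathbb T_{\mathfrak n}^-$.

**Theorem 4.2.** *For $\mathfrak n\in\mathcal N$ there are $R_{\mathfrak n}$-linear maps $B_{\mathfrak n}:\mathcal M_{\mathfrak n}\to H^1(K,\mathbb T_{\mathfrak n})$ and elements $L_{\mathfrak n}\in R_{\mathfrak n}[1/p]$ with the following properties.*

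*i) If $\mathfrak{nq}\in\mathcal N$ and $\mathrm{pr}$ is the projection to level $\mathfrak n$, then $\mathrm{pr}\circ B_{\mathfrak{nq}}=P_{\mathfrak q}\,B_{\mathfrak n}\circ\mathrm{pr}$.*

*ii) $\langle\mathrm{loc}^-B_{\mathfrak n}(y),y'\rangle=L_{\mathfrak n}\langle y,y'\rangle$ for all $y\in\mathcal M_{\mathfrak n}$ and $y'\in\mathcal Y_{\mathfrak n}$.*

*iii) The image of $L_1$ in $R[1/p]$ is $L_p$.*

*Proof.* Put $\mathfrak m=\mathfrak{fn}$ and $N=N_f|D_K|\mathbf N\mathfrak m$. Let $\mathfrak a$ run through integral representatives, prime to $p$, of the ray classes modulo $\mathfrak m$. Let $w_{\mathfrak m}$ be the number of units congruent to $1$ modulo $\mathfrak m$. By Theorem 2.2(i) we may define
$$\Phi_{\mathfrak n}=w_{\mathfrak m}^{-1}\sum_{\mathfrak a}\xi(\mathrm{Fr}_{\mathfrak a})^{-1}\otimes\Phi_{\varphi_{\mathfrak a,1}}:\ \mathbf H\longrightarrow\mathcal X_{\mathfrak n,C}.$$
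For geometric $x$ we have
$$\partial_x\circ\Phi_{\mathfrak n}=\frac{\Omega^{-k-1}}{k!}\,[\theta_{\mathfrak m}(\psi)],\qquad\theta_{\mathfrak m}(\psi)=\sum_{(\mathfrak b,\mathfrak m)=1}\psi(\mathfrak b)q^{\mathbf N\mathfrak b}.$$

The conductor of $\psi$ is $\mathfrak m/\mathfrak n_x$ for some $\mathfrak n_x\mid\mathfrak n$. So $\theta_{\mathfrak m}(\psi)$ is obtained from the newform $g=\theta(\psi)$ by stabilising at $\ell=\mathbf N\mathfrak q$, with $b=\psi(\mathfrak q)$, for each $\mathfrak q\mid\mathfrak n_x$. Proposition 2.3 and Lemma 3.1 show that $\Phi_{\mathfrak n}$ is $G_K$-equivariant, where $G_K$ acts on the target through $\xi$. We may therefore put
$$\mathcal B_{\mathfrak n}=\mathcal C_0^{-1}(1\otimes\Phi_{\mathfrak n})\mathcal Z_N\in H^1(K,\mathbb T_{\mathfrak n}\otimes_{R_{\mathfrak n}}\mathcal X_{\mathfrak n})_C .$$
Here $\mathcal X_{\mathfrak n}$ has trivial Galois action, and cohomology is taken with ramification restricted to $Np$. By (K1) and (K2),
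$$\partial_x\mathcal B_{\mathfrak n}=\frac{\mathcal E_2(x)}{k!}\prod_{\mathfrak q\mid\mathfrak n_x}P_{\mathfrak q}(x)\cdot\gamma_g(\mathrm{Eis}^{f,g}).\tag{4.1}$$

By (Im), $H^0(K,\mathbb T_{\mathfrak n}\otimes M)=0$ for every profinite $R_{\mathfrak n}$-module $M$. Thus $H^1(K,\mathbb T_{\mathfrak n}\otimes-)$ is left exact. In particular, the $\partial_x$ remain jointly injective on $H^1$. So (4.1) gives
$$\mathrm{pr}(\mathcal B_{\mathfrak{nq}})=P_{\mathfrak q}\mathcal B_{\mathfrak n}.\tag{4.2}$$

If $\lambda\equiv1/p\pmod{\mathfrak m}$, then $\lambda^{k+1}=\hat\psi(\phi)\psi((\lambda))$ by (2.1). Theorem 2.2(iii) and Lemma 3.1 therefore give
$$\mathsf U\circ\Phi_{\mathfrak n}=\xi(\phi)\,\Phi_{\mathfrak n}\circ\mathsf V^2 .$$
With Lemma 4.1, this yields $\mathsf U\mathcal B_{\mathfrak n}=\delta(\phi)\mathcal B_{\mathfrak n}$. By left exactness and Proposition 3.2, we may regard $\mathcal B_{\mathfrak n}$ as an element of $H^1(K,\mathbb T_{\mathfrak n}\otimes\mathcal Y_{\mathfrak n})_C$.

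Cup product with $\mathrm{loc}^-\mathcal B_{\mathfrak n}$, followed by the invariant map, is then an endomorphism $\mathsf A$ of $\mathcal Y_{\mathfrak n,C}$. Write $\Pi_x$ for the product in (4.1). Using (4.1), Propositions 3.2 and 2.3, and then (K3) and (K4), we find
$$\begin{aligned}
\partial_x\mathrm{Col}(\mathsf Ay')&=\pm\big\langle\log\mathrm{loc}^-\partial_x\mathcal B_{\mathfrak n},\ \exp^*y'_x\big\rangle\\
&=\pm\frac{\mathcal E_1(x)\mathcal E_2(x)}{k!}\,\Pi_x\,\big\langle\log\mathrm{Eis}^{f,g},\,e_f^*\otimes\omega_g\big\rangle\;\partial_x\mathrm{Col}(y')\\
&=\pm\,u(f)\,\Pi_x\,H_{\mathbf f}(f)\,L_p(f,g,1)\;\partial_x\mathrm{Col}(y').
\end{aligned}$$

Choose a splitting $G_{\mathfrak n}\cong\Gamma_K\times\Delta$ with $\Delta$ finite. Apply (1.1) to the twists of $\chi$ by the characters of $\Delta$. This gives an element $L_{\mathfrak n}\in R_{\mathfrak n,C}[1/p]$ with $x(L_{\mathfrak n})=\Pi_xH_{\mathbf f}(f)L_p(f,g,1)$ for all geometric $x$. It satisfies (iii). Lemma 3.1 shows that $\mathsf A=\pm uL_{\mathfrak n}$.

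Now put
$$B_{\mathfrak n}(y)=\pm u^{-1}\big(1\otimes\langle y,\,\cdot\,\rangle\big)\mathcal B_{\mathfrak n}.$$
Then (i) follows from (4.2), and (ii) follows from the formula for $\mathsf A$.

These maps are so far defined over $\mathcal O_C$. Choose one $\mathcal O$-linear retraction $\mathcal O_C\to\mathcal O$, and apply it to all $B_{\mathfrak n}$ and $L_{\mathfrak n}$. This preserves (i)–(iii). ∎

## 5. Selmer groups and main conjectures

### 5.1. The Selmer complex

Let $\mathcal K$ be the mapping fibre of $\mathbf R\Gamma(G_{K,\Sigma},\mathbb T)\to\mathbf R\Gamma(F,\mathbb T^-)$. This perfect complex commutes with base change [Ne]. By (Im) and global duality, its residual cohomology lies in degrees $1$ and $2$. Its Euler characteristic is zero. So it is represented by a square matrix over $R$, whose determinant we call $\mathcal D$.

For $v\nmid p$, Frobenius has infinite order in $\Gamma_K$. Hence every class in $H^1(K_v,\mathbb T)$ is unramified, and $H^2(K_v,\mathbb T)$ is torsion. Global duality gives an exact sequence
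$$0\to X(\mathbb T)\to H^2(\mathcal K)\to\mathcal H\to0,\qquad\mathcal H=\bigoplus_{v\in\Sigma,\ v\nmid p\infty}H^2(K_v,\mathbb T).\tag{5.1}$$

Fix a height one prime $\mathfrak P$ of $R$. Let $\epsilon$ be one of the four characters of $G_F$ given by $\mathbb T^\pm$ and $\mathbb T^\pm(-1)$. The elements $\epsilon(\sigma)-1$, for $\sigma\in1+p\mathcal O_F\subset I$, generate an ideal of height two. For each $\epsilon$ choose one of them outside $\mathfrak P$, and let $j$ be the product of the four.

The element $j$ kills $H^0(F,-)$ and $H^2(F,-)$ of $\mathbb T$ and of $\mathbb T^\pm$. The same holds after tensoring with any $R$-module, and for the Tate duals. The formula for $j$ also defines compatible elements of the rings $R_{\mathfrak n}$ with these properties.

Let $\mathcal M,\mathcal Y$ be the analogues over $R$ of $\mathcal M_{\mathfrak n},\mathcal Y_{\mathfrak n}$. Since $j\notin\mathfrak P$, their localisations at $\mathfrak P$ are free of rank two and in perfect duality. The obstruction to lifting an element to level $\mathfrak n$ lies in an $H^2$ killed by $j$. By compactness, elements of $j\mathcal M$ and $j\mathcal Y$ lift to systems compatible in $\mathfrak n$.

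Lift bases at $\mathfrak P$ in this way, and multiply one of them by the adjugate of the pairing matrix. We obtain compatible systems $y_1,y_2\in\varprojlim\mathcal M_{\mathfrak n}$ and $y_1',y_2'\in\varprojlim\mathcal Y_{\mathfrak n}$ such that, at every level,
$$\langle y_1,y_1'\rangle=\langle y_2,y_2'\rangle=d,\qquad\langle y_1,y_2'\rangle=\langle y_2,y_1'\rangle=0.\tag{5.2}$$
The image of $d$ in $R$ is not in $\mathfrak P$.

### 5.2. A bound at every point

Let $x:R\to\mathcal O'$ be any continuous $\mathcal O$-algebra map to the integers of a finite extension of $\mathrm{Frac}\,\mathcal O$, with $x(jdL_p)\ne0$. Let $\varpi$ be a uniformiser of $\mathcal O'$ and $\mathrm{ord}$ the normalised valuation. Put
$$T=\mathbb T\otimes_x\mathcal O',\qquad W=T\otimes\mathbb Q_p/\mathbb Z_p,\qquad W^*=T^\vee(1).$$
For a submodule $\mathcal L\subset H^1(F,T)$, let $S(\mathcal L)\subset H^1(K,W^*)$ be the group of classes that are finite, in the sense of Bloch–Kato, away from $p$ and orthogonal to $\mathcal L$ at $p$. Let $\mathcal L^+$ be the image of $H^1(F,T^+)$.

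**Proposition 5.1.** $\mathrm{length}\,S(\mathcal L^+)\le\mathrm{ord}\,x(j^3d^2L_p)$.

*Proof.* Let $\mu_1,\mu_2:H^1(F,T)\to\mathcal O'$ be the pairings with the specialisations of $y'_1,y'_2$. Put $\mathcal L=\ker\mu_2$, a saturated submodule containing $\mathcal L^+$. The class $x(j)y_{2,x}$ lifts to $H^1(F,T)$, so the image of $\mu_2$ contains $x(jd)$.

By Shapiro's lemma and Theorem 4.2(i), the classes $B_{\mathfrak n}(y_1)$ give an Euler system for $T$ over the fields $K(\mathfrak n)K_\infty$, $\mathfrak n\in\mathcal N$, in the sense of [Ru]. Let $c_{\mathfrak n}$ be its class over $K(\mathfrak n)$, and $c$ its class over $K$. Theorem 4.2 and (5.2) give
$$\mu_1(c)=x(dL_p),\qquad\mu_2(c)=0 .$$
They also show that every Galois conjugate of $c_{\mathfrak n}$ is orthogonal, above $p$, to the component $y'_{2,\mathfrak n}$ of $y'_2$ over $K(\mathfrak n)$. Let $\varpi^i$ be the largest power of $\varpi$ that divides $c$ in the torsion-free module $H^1(K,T)$.

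*The derivative classes at $p$.* Let $\kappa_{\mathfrak n}\in H^1(K,T/\varpi^m)$ be Kolyvagin's derivative classes [Ru, §4.4]. The construction of $\kappa_{\mathfrak n}$ and the proofs of its local properties involve only subfields of $K(\mathfrak n)K_\infty$.

The restriction of $\kappa_{\mathfrak n}$ to $K(\mathfrak n)$ is a linear combination of conjugates of $c_{\mathfrak n}$. Since $y'_{2,x}$ is the corestriction of $y'_{2,\mathfrak n}$, we get $\mu_2(\kappa_{\mathfrak n})\equiv0\pmod{\varpi^m}$. The localisation of $x(j)\kappa_{\mathfrak n}$ lifts to some $s\in H^1(F,T)$, and $\mu_2(s)\in\varpi^m\mathcal O'$. Hence $x(jd)s\in\mathcal L+\varpi^mH^1(F,T)$. So the localisation of $x(j^2d)\kappa_{\mathfrak n}$ lies in the image of $\mathcal L$.

*Kolyvagin's argument.* Put $d_0=i+\mathrm{ord}\,x(j^2d)$. We claim that
$$\mathrm{length}\,S(\mathcal L)\le d_0.\tag{5.3}$$

The group $\mathrm{SL}_2(\mathbb Z_p)$ is perfect, so (Im) also holds over the maximal abelian extension of $K$. A unipotent element gives Rubin's hypothesis $\mathrm{Hyp}(K,T)$. The element $-1$ shows that his error terms $n_W$ and $n_W^*$ vanish.

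Fix $n\ge d_0$ and put $m=n+d_0$. We choose primes $\mathfrak q_1,\dots,\mathfrak q_s$ by [Ru, Lemma 5.2.3]. That lemma is an application of Chebotarev's theorem, so their product can be taken in $\mathcal N$. Write $\kappa^{(a)}=x(j^2d)\kappa_{\mathfrak q_1\cdots\mathfrak q_a}$. The primes have these properties:

- the singular quotient of $H^1(K_{\mathfrak q_a},T/\varpi^m)$ is free of rank one over $\mathcal O'/\varpi^m$;
- localisation at $\mathfrak q_a$ preserves the order of $\kappa^{(a-1)}$;
- localisation at $\mathfrak q_1,\dots,\mathfrak q_s$ is jointly injective on $S(\mathcal L)[\varpi^n]$.

By [Ru, Theorems 4.5.1 and 4.5.4], $\kappa^{(a)}$ is finite away from $p\mathfrak q_1\cdots\mathfrak q_a$, and its singular part at $\mathfrak q_a$ has the same order as $\kappa^{(a-1)}$. Write the order of $\kappa^{(a)}$ as $\varpi^{m-d_a}$. This agrees with the definition of $d_0$, and $d_0\ge d_1\ge\dots\ge0$.

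The class $\varpi^{d_0-d_a}\kappa^{(a)}$ lies in $H^1(K,W)[\varpi^n]=H^1(K,T/\varpi^n)$. It satisfies the same local conditions there, because these come from saturated submodules. Its singular part at $\mathfrak q_a$ generates a submodule of colength $d_{a-1}-d_a$. Its singular parts at the later primes vanish.

These classes therefore generate a submodule of colength at most $d_0$ in the sum of the singular quotients modulo $\varpi^n$. By global reciprocity, $S(\mathcal L)[\varpi^n]$ injects into the annihilator of that submodule. As $n$ is arbitrary, this proves (5.3).

*Passage to $\mathcal L^+$.* By global duality, $S(\mathcal L^+)/S(\mathcal L)$ injects into the dual of
$$\mathcal L\big/\big(\mathcal L^++\mathcal O'\,\mathrm{loc}_p(\varpi^{-i}c)\big).$$
The module $H^1(F,T^-)$ has rank two, and $\mu_1,\mu_2$ are independent on it. Its torsion submodule is cyclic and killed by $x(j)$. So the kernel of $\mu_1$ on $\mathcal L/\mathcal L^+$ has length at most $\mathrm{ord}\,x(j)$. The displayed quotient thus has length at most $\mathrm{ord}\,x(jdL_p)-i$. Adding (5.3) proves the proposition. ∎

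### 5.3. Proof of Theorem A

Choose an element $P$ of the Fitting ideal of $\mathcal H$ that generates this ideal at $\mathfrak P$. Put $G=j^4d^2PL_p\neq0$, and let $x$ be a point with $x(G)\ne0$.

By global duality, the kernel of
$$H^2(\mathcal K\otimes_x\mathcal O')\longrightarrow H^2(F,T^+)\oplus(\mathcal H\otimes_x\mathcal O')$$
is dual to a subgroup of $S(\mathcal L^+)$. The two summands on the right have lengths at most $\mathrm{ord}\,x(j)$ and $\mathrm{ord}\,x(P)$. Proposition 5.1 gives
$$\mathrm{ord}\,x(\mathcal D)=\mathrm{length}\,H^2(\mathcal K\otimes_x\mathcal O')\le\mathrm{ord}\,x(G).$$
In particular $\mathcal D\ne0$, and $X(\mathbb T)$ is torsion by (5.1).

The inequality $|x(G)|\le|x(\mathcal D)|$ is trivial when $x(G)=0$, so it holds at every point. Proposition A.1 shows that $\mathcal D$ divides $G$. Localising (5.1) at $\mathfrak P$, we obtain
$$\mathrm{length}_{R_{\mathfrak P}}X(\mathbb T)_{\mathfrak P}=\mathrm{ord}_{\mathfrak P}\mathcal D-\mathrm{ord}_{\mathfrak P}P\le\mathrm{ord}_{\mathfrak P}L_p .$$
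This holds for every height one prime $\mathfrak P$, including those above $p$. ∎

## 6. Applications towards the full main conjecture

*Proof of Theorem B.* The family $\mathbf f$ is $p$-distinguished, and (Im) holds by [Ma]. So Theorem A applies. Let $f$ be the newform of $E$. The module $X(\mathbb T)$ does not depend on $\Sigma$, so we take $\Sigma$ to be the set of places dividing $pN_f\infty$.

*The algebraic side.* For $v\mid N_f$, the characteristic ideal of $H^2(K_v,\mathbb T)=\mathbb T(-1)_{G_{K_v}}$ is generated by
$$P_v=\det\big(1-\mathbf Nv^{-1}\mathrm{Fr}_v\mid\mathbb T_{I_v}\otimes\mathrm{Frac}\,R\big).$$
By (5.1), $\mathcal F=\mathcal D/\prod_vP_v$ generates $\mathrm{char}_RX(\mathbb T)$. Theorem A gives $L_p=h\mathcal F$ for some $h\in R$.

Let $R'$ be the specialisation of $R$ at $f$, or its cyclotomic quotient. The tame conductor is constant in $\mathbf f$, so $P_v$ specialises to the corresponding factor for $E$. The sequence (5.1) also holds over $R'$. Hence $\mathcal F$ specialises to a generator of $\mathrm{char}_{R'}X(\mathbb T\otimes R')$, taken to be zero if the module is not torsion.

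The module $X(\mathbb T\otimes R')$ differs from the dual of the classical Selmer group by the local term $H^2(F,\mathbb T^+\otimes R')$ [Ne, Ch. 9]. This term is finite, because there are finitely many primes above $p$ in $K_\infty$ and their residue fields are finite.

On the cyclotomic line, the Selmer group is the direct sum of those of $E$ and of its quadratic twist $E^K$ over the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$. By [BCS, Theorem 1.1.2], Mazur's main conjecture holds integrally for an elliptic curve with good ordinary reduction at $p>3$ under two conditions. The mod $p$ representation must be irreducible, and some $\sigma\in G_{\mathbb Q(\mu_{p^\infty})}$ must have coinvariants isomorphic to $\mathbb Z_p$ on the Tate module. Both $E$ and $E^K$ satisfy these conditions.

Let $x$ be the point given by $f$ and a finite order character $\nu$ of the cyclotomic $\mathbb Z_p$-extension, of large conductor and with Gauss sum $\mathfrak g(\nu)$. The real period of $E^K$ is $\Omega_E^-$ up to a $p$-adic unit. Hence
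$$|x(\mathcal F)|=\left|\frac{\mathfrak g(\nu)^2\,L(E,\nu,1)\,L(E^K,\nu,1)}{\Omega_E^+\Omega_E^-}\right|\ne0.\tag{6.1}$$
The characters $\nu$ and $\nu^{-1}$ are conjugate over $\mathbb Q_p$, so this does not depend on the convention for duals.

*The analytic side.* Apply (1.1) with $\psi=\mathbb 1$, together with Hida's interpolation formula [Hi; KLZ2, §2.7]. This gives
$$|x(L_p)|=\left|\frac{H_{\mathbf f}(f)}{\mathcal E_f}\cdot\frac{\mathfrak g(\nu)^2\,L(E,\nu,1)\,L(E^K,\nu,1)}{8\pi^2\langle f,f\rangle_{N_f}}\right|.\tag{6.2}$$

Since $E[p]$ is irreducible, we may replace $E$ by the optimal quotient $\pi_E:X_1(N_f)\to E$. Its Manin constant is prime to $p$, because $p\nmid2N_f$. By Ihara's lemma [LLZ, Proposition 4.3.6], the $p$-stabilisation map sends $T_{\mathbf f}$ onto $T_pE\otimes\mathcal O$. So $e_f^*$ pairs to a unit with the Néron differential $\omega_E$.

Up to a unit, $\pi_{E*}\omega_f=\deg(\pi_E)\,\omega_E$. Thus (K4) gives $|H_{\mathbf f}(f)/\mathcal E_f|=|\deg\pi_E|$. Comparing areas gives $8\pi^2\langle f,f\rangle_{N_f}=\deg(\pi_E)\,\Omega_E^+\Omega_E^-$ up to a unit.

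Therefore (6.1) and (6.2) agree, and $x(h)$ is a unit. Since $R$ is local, $h$ is a unit. This proves (i). Part (ii) follows by specialising at $f$, where $\mathcal F$ is non-zero by (6.1). ∎

**Remark 6.1.** For any $\mathbf f$ and $\chi$ as in §1.2, the same argument gives $L_p=h\mathcal F$ with $h\in R$, where $\mathcal F=\mathcal D/\prod_{v\in\Sigma,\,v\nmid p\infty}P_v$. So the integral three-variable main conjecture holds if and only if $|x(L_p)|=|x(\mathcal F)|\ne0$ at one point $x$.

## Appendix A. A divisibility criterion in normal rings

**Proposition A.1.** *Let $R$ be a normal domain, finite over a subring $\Lambda=\mathcal O[[T_1,\dots,T_n]]$. Let $\mathcal D,G\in R$ with $\mathcal D\ne0$. If $|x(G)|\le|x(\mathcal D)|$ for every continuous $\mathcal O$-algebra map $x:R\to\overline{\mathbb Z}_p$, then $\mathcal D$ divides $G$.*

*Proof.* Choose $0\ne\Delta\in\Lambda$ such that $R[1/\Delta]$ is free over $\Lambda[1/\Delta]$ and contains $1/\mathcal D$. Let $a/b$ be a coefficient of the characteristic polynomial of $G/\mathcal D$, with $a,b\in\Lambda$ coprime.

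At a point of the open polydisc where $\Delta\ne0$, the roots of this polynomial are values $x(G/\mathcal D)$. So $|a|\le|b|$ at such points, and by continuity on the whole polydisc.

The ring $\Lambda[1/p]$ is Jacobson. So an irreducible factor of $b$ not dividing $p$ would have a zero at which $a$ does not vanish, which is impossible. Hence $b$ is a unit times a power of a uniformiser of $\mathcal O$. If that power were positive, $a$ would have Gauss norm $1$. The Gauss norm is the supremum of $|a|$ on the polydisc, so this is also impossible.

Thus $b$ is a unit, and $G/\mathcal D$ is integral over $\Lambda$. It lies in $R$ by normality. ∎

## References

[BD] M. Bertolini, H. Darmon, *Iwasawa's main conjecture for elliptic curves over anticyclotomic $\mathbb Z_p$-extensions*, Ann. of Math. 162 (2005).

[BCS] A. Burungale, F. Castella, C. Skinner, *Base change and Iwasawa main conjectures for $\mathrm{GL}_2$*, arXiv:2405.00270.

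[BSV] A. Burungale, M. Sangiovanni Vincentelli, *Theta classes on modular curves and Euler systems I, II*, arXiv:2612.00677, arXiv:2612.04472.

[BL] K. Büyükboduk, A. Lei, *Iwasawa theory of twists of elliptic modular forms over imaginary quadratic fields at inert primes*, arXiv:2008.08411.

[Co] R. Coleman, *Division values in local fields*, Invent. Math. 53 (1979).

[CE] R. Coleman, B. Edixhoven, *On the semi-simplicity of the $U_p$-operator on modular forms*, Math. Ann. 310 (1998).

[CW] P. Colmez, S. Wang, *Une factorisation de la cohomologie complétée et du système de Beilinson–Kato*, arXiv:2104.09200.

[DLLZ] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023).

[Fa] G. Faltings, *Hodge–Tate structures and modular forms*, Math. Ann. 278 (1987).

[Gu] H. Gu, *Towards a finite-slope universal Rankin–Selberg $p$-adic $L$-function*, arXiv:2512.01184.

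[Hi] H. Hida, *A $p$-adic measure attached to the zeta functions associated with two elliptic modular forms II*, Ann. Inst. Fourier 38 (1988).

[Ka1] K. Kato, *Lectures on the approach to Iwasawa theory for Hasse–Weil $L$-functions via $B_{\rm dR}$*, Lecture Notes in Math. 1553 (1993).

[Ka2] K. Kato, *$p$-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[KLZ1] G. Kings, D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes for modular forms*, Amer. J. Math. 142 (2020).

[KLZ2] G. Kings, D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes and explicit reciprocity laws*, Camb. J. Math. 5 (2017).

[LLZ] A. Lei, D. Loeffler, S. L. Zerbes, *Euler systems for modular forms over imaginary quadratic fields*, Compos. Math. 151 (2015).

[LZ] D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes in Coleman families*, Res. Math. Sci. 3 (2016).

[Ma] J. Manoharmayum, *A structure theorem for subgroups of $\mathrm{GL}_n$ over complete local Noetherian rings with large residual image*, Proc. Amer. Math. Soc. 143 (2015).

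[Ne] J. Nekovář, *Selmer complexes*, Astérisque 310 (2006).

[Ru] K. Rubin, *Euler systems*, Ann. of Math. Studies 147 (2000).

[Sc] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).

[Sh] G. Shimura, *On elliptic curves with complex multiplication as factors of the Jacobians of modular function fields*, Nagoya Math. J. 43 (1971).

[SU] C. Skinner, E. Urban, *The Iwasawa main conjectures for $\mathrm{GL}_2$*, Invent. Math. 195 (2014).

[We] A. Weil, *Elliptic functions according to Eisenstein and Kronecker*, Springer (1976).
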